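\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theo}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\tf}{\tilde f}

\begin{document}

\title[Periodic orbits without the Jacobi identity]{Periodic orbits of hamiltonian equations without the Jacobi identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth reversible equation prescribing the curvature of a curve on the two-sphere has a closed solution. No variational principle, invariant volume or curvature condition is assumed. It follows that every nonholonomic Chaplygin system with shape space $S^2$ has a periodic orbit at each energy above the maximum of the potential, and that every affine connection on $S^2$ has a closed geodesic. The result is sharp. On $S^2$ there may be only one closed trajectory, and on the two-torus and on every sphere of dimension at least three there are kinetic hamiltonian systems on skew-symmetric algebroids with none.
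\end{abstract}

\maketitle

\section{Introduction}

Once constraints and symmetries have been eliminated, the equations of many mechanical systems take the form
\begin{equation}\label{ham}
\dot q^i=\frac{\partial H}{\partial p_i},\qquad
\dot p_j=-\frac{\partial H}{\partial q^j}+T_{ij}^k\,p_k\frac{\partial H}{\partial p_i},
\end{equation}
where $T^k_{ij}=-T^k_{ji}$ is a tensor field on the configuration manifold $Q$. These are the Hamilton equations of a bracket which, in general, does not satisfy the Jacobi identity. Balseiro, de Le\'on, Marrero and Mart\'{\i}n de Diego \cite{BLMM} showed that they can still be written as a symplectic equation on a vector bundle over $T^*Q$, and that the same holds for hamiltonian systems on any algebroid.

One would like to know which dynamical consequences of the symplectic formalism survive in this setting. Conservation of energy does. Conservation of volume does not \cite{FGM}. In this paper we study the existence of periodic orbits.

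Let $Q$ be closed and let $H$ be kinetic plus potential energy. If $T=0$, every energy level above the maximum of the potential carries a periodic orbit. On the two-sphere this question goes back to Poincar\'e \cite{Po} and was settled by Birkhoff \cite{Bi}. Simple closed geodesics were obtained by Lyusternik and Schnirelmann \cite{LS} (see also \cite{Gr}), and the reversible Finsler case is treated in \cite{DMMS}. For arbitrary $Q$ it is the theorem of Lyusternik and Fet \cite{LF}. The proofs of these theorems are variational.

For $T\neq0$ there is, in general, no action functional. With two degrees of freedom, Chaplygin's reducing multiplier restores one when the kinetic system preserves a smooth volume (see \cite{CCLM,EKMR}), but this condition fails already for simple rolling bodies \cite{BBM,BMB}. Degree theory, as used by Schneider \cite{Sc} for magnetic geodesics, does not need a functional. It needs a priori bounds on the length, which come from curvature assumptions. We know of no earlier existence result for arbitrary $T$ on $S^2$, or for an arbitrary affine connection on $S^2$.

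Our main result is that, on the two-sphere, \emph{invariance under time reversal is enough to force a periodic orbit} (Theorems \ref{main} and \ref{mech}). We also show that this is false on all spheres of higher dimension (Theorem \ref{sharp}).

The proof has two parts. If every trajectory crosses itself, we assign a phase to its successive simple loops. The phases define a principal $\Z$-bundle over the energy level, which cannot be trivial. This is impossible on $\R P^3$. The argument is in the spirit of Schwartzman's theory of cross-sections \cite{Sw}.

If some trajectory does not cross itself, it accumulates on a lamination. We then use a parabolic flow of curves, following Grayson \cite{Gr}, Angenent \cite{An1,An2,An3} and Oaks \cite{Oa}. This flow does not decrease length, but it decreases the intersection number with the lamination. We obtain a time-periodic solution by a Poincar\'e--Bendixson argument modelled on that of Fiedler and Mallet-Paret \cite{FM} (see also \cite{AF}). The tangent vectors of this solution sweep out a torus which traps the mechanical flow, and Brouwer's theorem gives the periodic orbit.

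In Section \ref{sec2} we reduce Equations (\ref{ham}) to a curvature equation and give three examples. Section \ref{sec3} contains the statements and the argument with loops. Laminations are studied in Section \ref{sec4}, and the proof is completed in Section \ref{sec5}. Section \ref{sec6} is devoted to systems without periodic orbits, and Section \ref{sec7} returns to the examples. Two appendices collect the quoted results and two elementary constructions.

\section{Algebroids and reversible equations}\label{sec2}

All the data in this paper are $C^\infty$. A \emph{skew-symmetric algebroid} is a vector bundle $E\to Q$ with an anchor map $E\to TQ$ and a skew-symmetric bracket of sections satisfying the Leibniz rule. We consider the case of a bijective anchor. Then $E=TQ$, and the bracket is
\[
B(Y,Z)=[Y,Z]+T(Y,Z)
\]
for a skew-symmetric $(1,2)$-tensor field $T$. Let $\GG$ be a riemannian metric with Levi-Civita connection $\nabla^\GG$, and let $H=\frac12|p|^2+V(q)$. The Hamilton equations (\ref{ham}) are equivalent to
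\begin{equation}\label{newton}
\nabla^\GG_{\dot q}\dot q=F(\dot q)-\mathrm{grad}\,V,\qquad \GG(F(w),w')=\GG(w,T(w,w')).
\end{equation}
The force $F$ is quadratic in the velocity and orthogonal to it.

Now let $M$ be an oriented riemannian surface, $\pi:SM\to M$ its unit tangent bundle and $J$ the rotation by $\pi/2$. The geodesic curvature $\kappa$ of a curve $\gamma$ with unit speed is measured with respect to the left normal $J\gamma'$. We call $\hat\gamma=\gamma'$ the \emph{lift} of $\gamma$ to $SM$.

\begin{definition}
A function $f\in C^\infty(SM)$ is \emph{reversible} if $f(-w)=-f(w)$. An \emph{$f$-geodesic} is a curve with unit speed such that $\kappa=f(\gamma')$. It is \emph{closed} if it is periodic.
\end{definition}

The lifts of the $f$-geodesics are the orbits of a flow $\psi_t$ on $SM$, and reversibility means that $\psi_t(-w)=-\psi_{-t}(w)$. Hence two geodesics which are tangent at a point coincide up to orientation. Moreover, $\psi_t(w)=-w$ never occurs, since it would give $\psi_{t/2}(w)=-\psi_{t/2}(w)$. So, if $\gamma(a)=\gamma(b)$ with $a<b$, then either this \emph{double point} $(a,b)$ is transversal or $b-a$ is a period of $\gamma$.

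\begin{prop}\label{reduction}
Let $Q=M$ and $h>\max V$. Up to parametrization, the solutions of (\ref{newton}) with energy $h$ are the geodesics of the reversible function
\[
f(w)=\GG(F(w),Jw)-\frac{dV(Jw)}{2(h-V)}.
\]
\end{prop}

\begin{proof}
If $|\dot q|^2=2(h-V)$, the tangential component of (\ref{newton}) holds automatically and the normal component is $\kappa=f$. The function $f$ is odd because $F$ is even.
\end{proof}

\subsection{First example. Chaplygin systems}\label{ex1}
Consider a nonholonomic mechanical system which is invariant under a free and proper group action, and whose constraint distribution is a principal connection. Its reduced equations on the shape space $Q$ have the form (\ref{newton}). The tensor $T$ is built from the curvature of the connection \cite{Ko,CCLM,BLMM}.

\subsection{Second example. A rolling body}\label{ex2}
Let a rigid body, bounded by a smooth closed surface of positive curvature, roll on a horizontal plane without slipping or spinning. This is a Chaplygin system for the group $SE(2)$. Its shape space is the sphere of vertical directions seen from the body, and $V$ is proportional to the height of the centre of mass \cite{BMB}.

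\subsection{Third example. Affine connections}\label{ex3}
Let $\nabla=\nabla^\GG+S$ be any affine connection. On a surface, its unparametrized geodesics are the geodesics of the reversible function $f(w)=-\GG(S(w,w),Jw)$. In any dimension, if $\nabla$ is metric and we take $B(Y,Z)=\nabla_YZ-\nabla_ZY$ and $V=0$, then $F(w)=-S(w,w)$. So (\ref{newton}) is the geodesic equation of $\nabla$.

\section{The main results and the phase of a geodesic loop}\label{sec3}

From here until the end of Section \ref{sec5}, $M$ is the two-sphere with an arbitrary riemannian metric. Thus $SM\cong\R P^3$.

\begin{theo}\label{main}
Every reversible function $f$ on $SM$ has a closed geodesic.
\end{theo}

\begin{theo}\label{mech}
Let $Q$ be $S^2$ or $\R P^2$. For every skew-symmetric algebroid structure on $TQ$ with the identity as anchor, every hamiltonian $H=\frac12|p|^2+V$ and every $h>\max V$, Equations (\ref{ham}) have a nonconstant periodic solution with energy $h$.
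\end{theo}

Theorem \ref{mech} follows from Theorem \ref{main} and Proposition \ref{reduction}, after lifting to $S^2$ if necessary. The first half of the proof of Theorem \ref{main} is the following result.

\begin{theo}\label{loops}
Every reversible function $f$ on $SM$ has a simple closed geodesic or an injective geodesic ray $[0,\infty)\to M$.
\end{theo}

For the rest of this section we assume that neither exists. Then there is a number $L_0$ such that no geodesic arc of length $L_0$ is injective. Otherwise a limit of longer and longer injective arcs would be a ray without transversal double points, and such a ray is injective or runs along a simple closed geodesic.

A \emph{simple loop} of a geodesic $\gamma:\R\to M$ is an interval $[a,b]$ such that $\gamma(a)=\gamma(b)$ and $\gamma$ is injective on $[a,b)$. The double point $(a,b)$ is transversal, so the loop has a \emph{sign}
\[
\epsilon[a,b]=\mathrm{sign}\det(\gamma'(b),\gamma'(a))\in\{1,-1\}.
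\]
A transversal double point has a unique continuation to nearby geodesics. The continuation of a simple loop is a simple loop with the same sign. The lengths of the simple loops are bounded above by $L_0$ and below by a positive constant.

\begin{lemma}\label{limit}
Let $\gamma_n\to\gamma$ be geodesics, and let $[a_n,b_n]$ be a simple loop of $\gamma_n$, with $a_n\to a$ and $b_n\to b$. Then $(a,b)$ is a transversal double point of $\gamma$, and one of the following holds:
\begin{enumerate}
\item $[a,b]$ is a simple loop of $\gamma$;
\item there is $t\in(a,b)$ such that $[a,t]$ and $[t,b]$ are simple loops of $\gamma$ with the same sign, and $[a_n,b_n]$ has the opposite sign for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The geodesic $\gamma$ has no transversal double point with both parameters in $(a,b)$, since it would persist. It has no period smaller than $b-a$ either. Indeed, it would then be closed and not simple, and the two parameters of a transversal double point could be chosen in $(a,b)$. So $\gamma$ is injective on $(a,b)$.

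If (1) fails, there is exactly one $t\in(a,b)$ with $\gamma(t)=\gamma(a)=:p$. Then $[a,t]$ and $[t,b]$ are simple loops whose images meet only at $p$. Put $u=\gamma'(a)$, $m=\gamma'(t)$ and $w=\gamma'(b)$. The vector $m$ is transversal to $u$ and to $w$. The half-branches $u$ and $-w$ lie on the same side of $m$, because otherwise the closed curve $\gamma_n|_{[a_n,b_n]}$ would cross itself near $p$.

Suppose that this side is the left one; the other case is symmetric. Then $\det(m,u)>0$ and $\det(w,m)>0$, so both loops have sign $1$. The first loop has half-branches $u,-m$ at $p$, and the second one has $m,-w$. By the Jordan curve theorem these two pairs do not separate each other. Since $u\neq-w$, the counterclockwise order is $m,-w,u,-m$. Hence $\det(w,u)<0$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{loops}]
Two distinct simple loops of a geodesic are never nested. They are locally finite, by Lemma \ref{limit} with $\gamma_n=\gamma$, and every interval of length $L_0$ contains one. So they form a sequence $\ell_j=[a_j,b_j]$, $j\in\Z$, in which $a_j$ and $b_j$ are strictly increasing. Let $\epsilon_j$ be the sign of $\ell_j$. A \emph{phase} for the geodesic is a function $\vartheta$ on its simple loops such that $\vartheta(\ell_j)\in\Z$ if $\epsilon_j=1$, $\vartheta(\ell_j)\in\Z+\frac12$ if $\epsilon_j=-1$, and
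\begin{equation}\label{phase}
\vartheta(\ell_{j+1})-\vartheta(\ell_j)=
\begin{cases}1&\text{if }\epsilon_{j+1}=\epsilon_j,\\[2pt] \frac12&\text{if }\epsilon_{j+1}\neq\epsilon_j.\end{cases}
\end{equation}
Phases exist and are unique up to an additive integer.

We claim that \emph{the difference of phase between two simple loops does not change when they are continued to nearby geodesics}. It is enough to consider $\ell_j$ and $\ell_{j+1}$. Suppose that $\gamma_n\to\gamma$ and that $\gamma_n$ has a simple loop $[a_n',b_n']$ strictly between their continuations. A limit $[a,b]$ of these intervals satisfies $a_j\le a\le a_{j+1}$ and $b_j\le b\le b_{j+1}$.

If $[a,b]$ were a simple loop, it would be $\ell_j$ or $\ell_{j+1}$, contrary to the uniqueness of the continuation. So we are in case (2) of Lemma \ref{limit}, and the inequalities force $[a,t]=\ell_j$ and $[t,b]=\ell_{j+1}$. Therefore $\epsilon_j=\epsilon_{j+1}$, and the new loop has the opposite sign. It is the only new loop, since it is the continuation of the double point $(a_j,b_{j+1})$. In (\ref{phase}), an increment $1$ is thus replaced by $\frac12+\frac12$. This proves the claim.

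For $w\in SM$, let $P_w$ be the set of phases of the geodesic with initial velocity $w$. Evaluation on the continuation of a simple loop gives a local trivialization of $\bigcup_wP_w$. By the claim, these trivializations define a principal $\Z$-bundle over $SM$. Since $\pi_1(SM)$ is finite, the bundle has a continuous section $w\mapsto\vartheta_w$.

Let $\Theta(w)$ be the value of $\vartheta_w$ on the first simple loop $[a,b]$ with $a\ge0$. Near any point, $\Theta$ lies between the values of the section on the continuations of two fixed loops. So $\Theta$ is bounded on the compact manifold $SM$. On the other hand, along an orbit $\psi_t(w)$ the loops are only translated in time, and the section keeps its values on them. By (\ref{phase}), $\Theta(\psi_tw)\to\infty$ as $t\to\infty$. This is a contradiction.
\end{proof}

\section{Geodesic laminations and an auxiliary equation}\label{sec4}

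In this section and the next one we assume that $f$ has \emph{no closed geodesic}, and we look for a contradiction.

By Theorem \ref{loops} there is an injective geodesic ray. Let $\Lambda\subset SM$ be a minimal set contained in the $\omega$-limit set of its lift, and put $|\Lambda|=\pi(\Lambda)$. The geodesics whose lifts lie in $\Lambda$ will be called \emph{leaves}. They do not cross each other or themselves, because the ray is injective. If $\Lambda$ and $-\Lambda$ were disjoint, $\pi$ would be injective on $\Lambda$, and the Poincar\'e--Bendixson theorem (A4) of Appendix A would give a closed leaf. Hence
\[
\Lambda=-\Lambda .
\]

Near a point of $|\Lambda|$ there are coordinates $(x,y)$ in which $|\Lambda|$ is a union of disjoint graphs $y=y_t(x)$ of small slope, with $t=y_t(0)$ in a compact set $C\subset\R$. We call such a chart a \emph{box}, and the graphs its \emph{plaques}. We take boxes so small that two distinct geodesic arcs in one of them meet at most once.

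The set $C$ contains no interval. Otherwise the vectors of $\Lambda$ over the interior of $|\Lambda|$ would form a nonempty open invariant subset of $\Lambda$. By minimality $|\Lambda|$ would be open, hence equal to $M$, and the sphere would carry a continuous line field.

Choose an invariant probability measure on $\Lambda$ which is symmetric under $w\mapsto-w$. It induces measures $\mu$ on the sets $C$ which are invariant under sliding along the leaves. They have full support, by minimality, and no atoms, because no leaf is closed. In particular the sets $C$ may be taken to be Cantor sets. For a curve $c$ in a box we put
\[
i(c)=\int_C\#\{s:\ c(s)\text{ lies on the plaque }t\}\,d\mu(t),
\]
and we extend $i$ to all curves by additivity.

We will use the following observation. Suppose that the tangent vectors of some $C^1$ arcs of bounded length tend uniformly to $\Lambda$. A uniform limit of these arcs lies in $|\Lambda|$, and so in a single leaf. Therefore:
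\begin{equation}\label{near}
\text{a subsequence converges in the $C^1$ sense to an arc of a leaf.}
\end{equation}

\begin{prop}\label{sweep}
For every $\varepsilon>0$ there is a continuous family $c_\lambda$, $0\le\lambda\le1$, of smooth embedded oriented closed curves with the following properties. Each $c_\lambda$ meets every plaque in a finite set, and $i(c_\lambda)<\varepsilon$. The curve $c_0$ bounds an arbitrarily small disc on its left, and $c_1$ bounds an arbitrarily small disc on its right.
\end{prop}

The proof is given in Appendix B. Next, we will change $f$ in a way that curves with small $i$ do not detect. A closed polygon with geodesic sides is \emph{admissible} if its vertices lie on $|\Lambda|$ and, at each vertex, the incoming and outgoing velocities point strictly to the same side of the leaf.

\begin{lemma}\label{polygon}
For every $\eta>0$ there is an admissible polygon such that each of its tangent vectors is within $\eta$ of $\Lambda$, and each vector of $\Lambda$ is within $\eta$ of one of its tangent vectors.
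\end{lemma}

\begin{proof}
Choose $w\in\Lambda$ whose plaque is accumulated by other plaques from both sides, and put $q=\pi(w)$. Follow the leaf of $w$ until its lift has become $\eta/2$-dense in $\Lambda$, and then until it returns to the transversal through $q$ with velocity very close to $w$. Call this arc $\ell$. Its end point is different from $q$; say that it lies to the left of the plaque of $q$.

Divide $\ell$ into $n$ pieces whose lengths lie between $r/2$ and $r$, where $r$ is a small constant depending only on the boxes. Choose leaf arcs $\ell_0=\ell,\ell_1,\dots,\ell_{n-1}$, each to the right of the previous one, and all of them much closer to $\ell$ than the end point of $\ell$ is to $q$. Let $p_0=p_n=q$, and let $p_j\in\ell_j$ be close to the $j$-th division point. Join $p_j$ to $p_{j+1}$ by a short geodesic.

For each $j$, the point $p_{j+1}$ lies to the right of the plaque of $p_j$, and $p_j$ lies to the left of the plaque of $p_{j+1}$. So all the sides cross the leaves from left to right at the vertices. They are as close to $\ell$ as we wish in the $C^1$ sense.
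\end{proof}

\begin{prop}\label{aux}
There are a reversible function $\tf$, a number $\varepsilon_0>0$ and two closed $\tf$-geodesics $\Gamma_1,\Gamma_2$, crossing each other transversally, such that:
\begin{enumerate}
\item $\tf=f$ near $\Lambda$, and every closed $\tf$-geodesic $g$ with $i(g)<\varepsilon_0$ is an $f$-geodesic;
\item the lifts $\hat\Gamma_1$ and $\hat\Gamma_2$ have neighbourhoods foliated by closed orbits of the flow of $\tf$;
\item every closed $\tf$-geodesic meets $\Gamma_1\cup\Gamma_2$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. Modifications at a vertex.} Let $p$ be a vertex of an admissible polygon. Take coordinates centred at $p$ in which its plaque is $y=0$. Let $I_p$ be a compact interval of directions containing the incoming and outgoing directions in its interior, with $I_p\subset(4\delta,\pi-4\delta)$ for some $\delta>0$. Let $\OO_p$ be the set of unit vectors based within a distance $\varrho$ of $p$ and with direction in $I_p$ or $-I_p$. Here $-I_p$ denotes the opposite directions.

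Choose a coordinate disc $U_p$ around $p$ so small that in it the plaques make angles less than $\delta$ with the horizontal, and $f$-geodesic arcs turn by less than $\delta$. Suppose that $\tf=f$ at all the vectors over $U_p$ which make an angle greater than $2\delta$ with the horizontal, except possibly in $\OO_p$.

Consider an $\tf$-geodesic through $\OO_p$. Whenever it leaves $\OO_p$, it follows an $f$-geodesic with initial direction in $\pm I_p$. So it makes an angle greater than $3\delta$ with the horizontal until it leaves $U_p$, in both time directions. If $\varrho$ is small, it therefore joins $\{y<-d\}$ to $\{y>d\}$ within $U_p$. Here $d>0$ depends only on $U_p$ and $\delta$, and not on the values of $\tf$ in $\OO_p$. Consequently:
\begin{equation}\label{safe}
\text{it crosses every graph over the $x$-axis which is close enough to $y=0$.}
\end{equation}

\emph{Step 2. Two polygons.} Let $\Pi_1$ be an admissible polygon. By sliding its vertices slightly along their leaves, we may assume that no vertex lies on a non-adjacent side. Choose pairwise disjoint discs $U_p$ for its vertices.

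Since no plaque is isolated, some side of $\Pi_1$ crosses a leaf at an interior point. By minimality, there are a compact arc $\sigma$ in the interior of that side and a number $L_1$ such that every leaf arc of length $L_1$ crosses $\sigma$ transversally, at a point interior to both arcs.

Let $\Pi_2$ be given by Lemma \ref{polygon}, with a small $\eta$ to be fixed below. By sliding its vertices, we may assume that no vertex of $\Pi_1\cup\Pi_2$ lies on a non-adjacent side. For each vertex $p$ of $\Pi_2$, choose $I_p$ and $\varrho$ so that $\OO_p$ is within $2\eta$ of $\Lambda$, and choose $U_p$ away from all the other vertices.

Take all the radii $\varrho$ small, and round off each corner by a smooth arc whose lift lies in the interior of $\OO_p$. We obtain smooth closed curves $\Gamma_1\supset\sigma$ and $\Gamma_2$, and $\pm\hat\Gamma_1$, $\pm\hat\Gamma_2$ are four disjoint embedded circles. The function $\kappa-f$ on these circles extends to an odd function on $SM$ supported in $\OO=\bigcup_p\OO_p$. Adding it to $f$, we get a reversible function $\tf$ for which $\Gamma_1$ and $\Gamma_2$ are geodesics. By Lemma \ref{closing} in Appendix B, a further change supported in $\OO$ gives (2). For small $\eta$ and $\varrho$, the hypothesis of Step 1 holds at every vertex.

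\emph{Step 3. Verification.} The compact set $\OO$ is disjoint from $\Lambda$. By (\ref{safe}), an $\tf$-geodesic whose lift meets $\OO_p$ crosses a fixed set of plaques of positive measure. There are finitely many vertices, so (1) follows.

Let $g$ be a closed $\tf$-geodesic. Its lift meets $\OO$, since $f$ has no closed geodesic. Suppose first that it meets $\OO_p$ for a vertex $p$ of $\Pi_1$. If $\eta$ is small then, by (\ref{near}), $\Gamma_2$ contains a graph close to the plaque of $p$. So $g$ crosses $\Gamma_2$ by (\ref{safe}).

Otherwise, $\hat g$ meets $\OO$ only at vectors within $2\eta$ of $\Lambda$, and between these visits it follows the flow of $f$. Hence, for a time $L_1$ after a visit, its distance to $\Lambda$ is bounded by a quantity which tends to zero with $\eta$. By (\ref{near}), $g$ crosses $\sigma$ if $\eta$ is small. This proves (3). For the same reason $\Gamma_2$ crosses $\sigma$.
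\end{proof}

\section{The parabolic flow and the proof of the main theorem}\label{sec5}

In this section, geodesics, the flow $\psi_t$ and its generator $X$ refer to $\tf$. The leaves are still geodesics. We consider families $\gamma_\tau$ of closed curves moving in the direction of the left normal with velocity
\begin{equation}\label{flow}
v=\kappa-\tf(\gamma').
\end{equation}
The facts (A1)--(A3) that we quote about this equation are stated in Appendix A.

Let $s$ be the arc length. For $\varphi\in C^\infty(M)$, let $X^2\varphi$ be its second derivative along geodesics, which is a function on $SM$. Along a solution of (\ref{flow}) we have $\varphi_\tau=v\,d\varphi(J\gamma')$ and $\varphi_{ss}=X^2\varphi+v\,d\varphi(J\gamma')$. Therefore
\begin{equation}\label{heat}
\varphi_\tau-\varphi_{ss}=-X^2\varphi,\qquad
\frac{d}{d\tau}\int\varphi\,ds=-\int(X^2\varphi+\varphi\kappa v)\,ds .
\end{equation}

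We call a metric ball \emph{small} if $X^2d^2\ge1$ over it, where $d$ is the distance to its centre. All balls of sufficiently small radius are small. By (\ref{heat}) and the maximum principle, a solution inside a small ball stays there and has a finite existence time. Conversely, by (A3), an embedded solution with finite existence time enters a small ball. So the embedded curves that shrink to a point, with the vanishing disc on their left, form an open set. The same holds for the right side.

\subsection{A bounded solution}

\begin{lemma}\label{mono}
Let $\gamma_\tau$, $\tau\ge0$, be a solution such that $\gamma_0$ contains no arc of a leaf. Then $i(\gamma_\tau)$ is nonincreasing. If it is finite, it decreases strictly across any positive time at which $\gamma_\tau$ is tangent to a leaf. For almost every $\tau$, one has $i(\gamma_\tau)\le\liminf i(c_n)$ whenever $c_n\to\gamma_\tau$ in the $C^1$ sense.
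\end{lemma}

\begin{proof}
By (A2), no $\gamma_{\tau_0}$ contains an arc of a leaf. Since the sets $C$ are totally disconnected, we can divide $\gamma_{\tau_0}$ into arcs with end points outside $|\Lambda|$, each of which lies in a box or misses $|\Lambda|$. For $\tau$ near $\tau_0$ the end points remain outside $|\Lambda|$. By (A2), the number of intersections of each arc with each plaque is nonincreasing, and we integrate with respect to $\mu$.

At a tangency with a plaque, this number drops between two nearby times at which the intersections are transversal. It then drops for all the neighbouring plaques as well, and these have positive measure.

Finally, each plaque is tangent to $\gamma_\tau$ only at isolated times. By Fubini's theorem, almost every $\gamma_\tau$ is transversal to almost every plaque. The last assertion follows from Fatou's lemma.
\end{proof}

The set $\Gamma_1\cup\Gamma_2$ is a connected graph. The components of its complement, which we call \emph{faces}, are open discs with geodesic sides and at least one corner. All their angles are less than $\pi$.

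\begin{lemma}\label{faces}
Let $K$ be a compact subset of a face $P$, and let $R>0$. There is a smooth function $\varphi>0$ near $K$ such that $X^2\varphi\ge R\varphi$ over $K$. Moreover, every closed solution of (\ref{flow}) starting in $P$ has a finite existence time.
\end{lemma}

\begin{proof}
Round off the corners of $P$ from the inside. We obtain a smooth embedded curve $c_0$, with $K$ on its left, such that $v\ge0$ and $v\not\equiv0$. Let $c_\tau$ be the corresponding solution. Since $v$ satisfies a linear parabolic equation, $v>0$ for $\tau>0$, and the curves move strictly inwards. The enclosed area $A$ and the length $L$ satisfy
\[
\frac{dA}{d\tau}=-\int v\,ds,\qquad
\frac{dL}{d\tau}=-\int\kappa v\,ds\le-\int v^2ds+\max|\tf|\int v\,ds .
\]
So $L$ and $\iint v^2\,ds\,d\tau$ are bounded.

Suppose that the solution exists for all time. Then $L$ is also bounded below, and $\int v^2ds\to0$ along a sequence of times. A subsequence of these curves converges in the $C^1$ sense to a closed geodesic inside $P$. This contradicts Proposition \ref{aux}(3). Hence, by (A3), $c_\tau$ shrinks to a point $o$ in finite time. The last assertion of the lemma follows, because any closed curve in $P$ is enclosed by a suitable $c_0$, and disjoint solutions remain disjoint.

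Define $u=-\tau$ on $c_\tau$. This function is smooth inside $c_0$, except at $o$. At a vector tangent to one of its level curves we have $X^2u=1$, by (\ref{heat}). Hence $X^2u+\lambda(Xu)^2$ has a positive lower bound for large $\lambda$, over any compact set inside $c_0$ which avoids $o$.

Choose a smooth function $\varphi_1>0$ such that $X^2\varphi_1\ge R\varphi_1$ over a ball $B$ around $o$. Near $o$, a small constant plus the squared distance to $o$ will do. Choose a level $u_0$ whose curve lies in the interior of $B$. Put $\varphi_2=\chi(u)$, where $\chi(u)=\exp(\lambda u-(u-u_0)^{-1})$ for $u>u_0$ and $\chi=0$ otherwise. Then $\chi''\ge(\lambda-1)\chi'$ and $\chi'\ge\lambda\chi$. So $X^2\varphi_2\ge(R+1)\varphi_2$ over $K$ if $\lambda$ is large. Since $\varphi_2>0$ outside the interior of $B$, the function $\varphi=\varphi_1+a\varphi_2$ has the required property for large $a$.
\end{proof}

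\begin{prop}\label{bounded}
An embedded solution $\gamma_\tau$ which exists for all $\tau\ge0$ has bounded length. Its orbit is relatively compact in the space of embedded curves, with the $C^\infty$ topology.
\end{prop}

\begin{proof}
By Proposition \ref{aux}(2), each $\Gamma_j$ belongs to a two-parameter family of closed geodesics $\Gamma_{j,z}$ whose lifts foliate a neighbourhood of $\hat\Gamma_j$. Here $z$ ranges over a small disc. The function
\[
N(\tau)=\sum_{j=1,2}\int\#(\gamma_\tau\cap\Gamma_{j,z})\,dz
\]
is nonincreasing, by (A2). By the area formula, $N(\tau)$ is the integral along $\gamma_\tau$ of a Crofton density. This density is the integral of the absolute value of the sine of the angle with $\gamma_\tau'$, against a positive weight, over the directions of the curves $\Gamma_{j,z}$ through the point. It is bounded above everywhere. It is bounded below by a positive constant over an open neighbourhood $\NN$ of $\Gamma_1\cup\Gamma_2$, because there these directions contain an interval of definite size. So the length of $\gamma_\tau\cap\NN$ is bounded.

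By Lemma \ref{faces}, there is a smooth function $\varphi>0$ on $M$ such that $X^2\varphi\ge(1+\frac14\max\tf^2)\varphi$ over $M\setminus\NN$. Since $-\kappa v\le\frac14\tf^2$, Equation (\ref{heat}) gives
\[
\frac{d}{d\tau}\int\varphi\,ds\le-\int\varphi\,ds+\mathrm{const}\cdot\mathrm{length}(\gamma_\tau\cap\NN).
\]
Hence the length $L$ is bounded above. It is bounded below because the curve never enters a small ball.

From $dL/d\tau\le-\frac12\int\kappa^2ds+\mathrm{const}\cdot L$, every time interval of length one contains a time at which $\int\kappa^2ds$ is below a fixed constant. Let $\tau_n\to\infty$. By (A1), after passing to a subsequence, there are times $\sigma_n\in[\tau_n-3,\tau_n-1]$ such that $\gamma_{\sigma_n+\tau}$ converges smoothly, for small $\tau\geq0$, to an immersed solution.

The limit has no transversal double points. It is not a multiple cover, since on an oriented surface a multiply covered curve is not a $C^1$ limit of embedded curves. By (A2), it is therefore embedded for $\tau>0$. It cannot shrink to a point, because that is an open condition. So it exists for all time, by (A3). By continuous dependence, a subsequence of $\gamma_{\tau_n}$ converges smoothly to an embedded curve.
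\end{proof}

\subsection{A periodic solution}

Fix $\varepsilon<\varepsilon_0/2$ and take the family $c_\lambda$ of Proposition \ref{sweep}. The curves $c_0$ and $c_1$ shrink to points with the vanishing discs on opposite sides. Since $[0,1]$ is connected, the solution starting at some $c_\lambda$ exists for all time. By Proposition \ref{bounded}, its $\omega$-limit set contains a compact minimal set $\WW$ of embedded oriented curves. Equation (\ref{flow}) defines a flow on $\WW$, by the backward uniqueness in (A2).

By Lemma \ref{mono}, $i\le\varepsilon$ at almost every time on each orbit in $\WW$. By monotonicity, $i\le\varepsilon$ on all of $\WW$. In particular $\WW$ contains no geodesic: by Proposition \ref{aux}(1), this would be a closed $f$-geodesic.

\begin{prop}\label{periodic}
The curves of $\WW$ are transversal to $\Gamma_1$, to $\Gamma_2$ and to the leaves. Two of them with different images are transversal to each other, and on each of them $v$ has only simple zeros. Moreover, $\WW$ is a single periodic orbit of (\ref{flow}).
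\end{prop}

\begin{proof}
Let $\gamma_\tau$, $\tau\in\R$, be a solution in $\WW$. It returns arbitrarily close to each of its positions at arbitrarily large times. The number of its intersections with $\Gamma_j$ is nonincreasing, and it is stable under perturbation at times of transversality. So it is constant, and there are no tangencies, by (A2). The same argument applies to the zeros of $v$. It also applies to the intersections of $\gamma_\tau$ with $\gamma_{\tau+\sigma}$ for fixed $\sigma$, if their images are different. For the leaves we use the strict decrease and the semicontinuity in Lemma \ref{mono}.

Suppose that two curves $\gamma_0,c\in\WW$ with different images are tangent. Their number of intersections drops between two times $-\delta$ and $\delta$ of transversality. By minimality we can approximate $c$ by some $\gamma_\sigma$. The number of intersections of $\gamma_\tau$ and $\gamma_{\tau+\sigma}$ then drops too, which is impossible.

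By Lemma \ref{faces}, the curves of $\WW$ do not lie in a face. So they cross one of the $\Gamma_j$. Let $\widetilde\WW$ be the set of pairs formed by a curve of $\WW$ and a parameter of $\Gamma_j$ at which the curve crosses $\Gamma_j$ from right to left. It is a finite covering of $\WW$, and the flow lifts to it.

The position and the angle of the crossing define a continuous map from $\widetilde\WW$ to the annulus $S^1\times(0,\pi)$. This map is injective, by the transversality just proved. The velocity of the image point is continuous and never vanishes. Indeed, the position moves if $v\neq0$ at the crossing, and the angle changes at the rate $v_s\ne0$ if $v=0$. By (A4), $\widetilde\WW$ contains a periodic orbit. Hence the minimal set $\WW$ is a periodic orbit.
\end{proof}

\subsection{A trapping torus}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\WW=\{\gamma_\tau\}$, with least period $\tau_*$, and let $\TT\subset SM$ be the union of the lifts $\hat\gamma_\tau$.

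\emph{Step 1. The flow crosses $\TT$ in one direction.} Let $e_1,e_2$ be the horizontal vector fields on $SM$ which project at $w$ onto $w$ and $Jw$. Let $e_3$ be the generator of the rotation of the fibres. If the curves are parametrized so that they move normally, then
\[
\partial_s\hat\gamma=e_1+\kappa e_3,\qquad
\partial_\tau\hat\gamma=ve_2+v_se_3,\qquad X=e_1+\tf e_3=\partial_s\hat\gamma-ve_3 .
\]
By Proposition \ref{periodic}, $(v,v_s)$ never vanishes and the lifts are pairwise disjoint. So $\TT$ is an embedded torus, and it is disjoint from $\Lambda$. In the frame $e_1,e_2,e_3$,
\begin{equation}\label{square}
\det(\partial_s\hat\gamma,\partial_\tau\hat\gamma,X)=-v^2 .
\end{equation}

Since $SM$ is a rational homology sphere, $\TT$ separates it into two open sets, and each of them has first Betti number one. Let $\UU$ be the one containing the connected set $\Lambda$, and let $\VV$ be the other one. By (\ref{square}), $X$ points weakly to the same side of $\TT$ everywhere. After reversing the orientation of the curves if necessary, it points towards $\VV$. Then $\overline\VV$ is forward invariant.

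No orbit segment lies in $\TT$. Indeed, such a segment would be contained in $\{v=0\}$, and there $X=\partial_s\hat\gamma$ is transversal to $\{v=0\}$ within $\TT$. Hence
\begin{equation}\label{trap}
\psi_t(\overline\VV)\subset\VV\qquad\text{for }t>0 .
\end{equation}

\emph{Step 2. The sets $\overline\VV$ and $-\overline\VV$ are disjoint.} If $\TT$ meets $-\TT$, then two curves of $\WW$ have the same image and opposite orientations, so $\TT=-\TT$. As $\Lambda=-\Lambda$, this gives $\VV=-\VV$. But $-\overline\VV$ is backward invariant, which contradicts (\ref{trap}). So $-\TT$ lies in $\VV$ or in $\UU$.

If $-\TT\subset\VV$, the connected set $\overline\UU$ contains $\Lambda$ and misses $-\TT$. Then $\overline\UU\subset-\UU$, and by symmetry $-\overline\UU\subset\UU$. This gives $\overline\UU\subset\UU$, which is absurd. So $-\TT\subset\UU$, and $\TT\subset-\UU$. The connected set $\overline\VV$ contains $\TT$ and misses $-\TT$, so it lies in $-\UU$. This proves the assertion. In particular, no vector of $\VV$ is tangent to any $\gamma_\tau$.

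\emph{Step 3. Every forward orbit in $\VV$ crosses $\gamma_0$ infinitely often.} Otherwise there is a nonempty compact invariant set $\mathcal K\subset\overline\VV$ whose geodesics never cross $\gamma_0$ transversally. By (\ref{trap}), $\mathcal K\subset\VV$. So $\pi(\mathcal K)$ misses $\gamma_0$.

The set of times $\tau$ at which $\gamma_\tau$ meets $\pi(\mathcal K)$ is closed. It is also open, by transversality, and hence it is empty. The fibre of $SM$ over a point of $\pi(\mathcal K)$ therefore misses $\TT$ and meets $\VV$. So it is contained in $\VV$, contrary to Step 2.

\emph{Step 4. A closed geodesic in $\VV$.} Let $\mathcal A$ be the open annulus of unit vectors based on $\gamma_0$ and pointing to its left. By Step 3 and transversality, the first return map $P$ of $\VV\cap\mathcal A$ is well defined and continuous.

For $0<\tau<\tau_*$, the curve $\gamma_\tau$ crosses $\gamma_0$ transversally at a constant number $2k$ of points. So $\TT\cap\mathcal A$ consists of $k$ disjoint embedded arcs. Both ends of each arc tend to the boundary circle $\hat\gamma_0$. These arcs cut $\mathcal A$ into at most $k$ open discs and one further component, which is adjacent to $-\hat\gamma_0$. That component lies outside $\VV$, by Step 2. Thus $\VV\cap\mathcal A$ is a nonempty union of at most $k$ open discs. In particular $k\ge1$, and $P^m(\Delta)\subset\Delta$ for one of the discs $\Delta$ and some $1\le m\le k$.

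A geodesic cannot cross $\gamma_0$ four times in an arbitrarily short time, since in the limit $v$ would have a multiple zero. So the return time of $P^{2m}$ is at least some $t_0>0$. By (\ref{trap}) and Step 2, $\psi_{t_0}(\overline\VV)\cap\Delta$ is compact, and it contains $P^{2m}(\Delta)$. By Brouwer's theorem, $P^{2m}$ has a fixed point. We obtain a closed geodesic $g$, possibly iterated, whose lift lies in $\VV$ and which crosses $\gamma_0$ exactly $4m\le4k$ times.

\emph{Step 5. The value of $i(g)$.} Let $w\in SM\setminus\Lambda$. If $\pi(w)\in|\Lambda|$, take a box around $\pi(w)$. Near $w$, consider the measure of the set of plaques below the base point, with the sign chosen so that it increases in the direction of $w$. If $\pi(w)\notin|\Lambda|$, consider a constant function near $w$. On overlaps, these continuous local functions differ by locally constant functions. So they define a class $\xi\in H^1(SM\setminus\Lambda;\R)$, and $\xi(\hat c)=i(c)$ for every closed curve $c$ transversal to the leaves.

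Similarly, intersection with $\mathcal A\cup(-\mathcal A)$, cooriented at each vector by that vector, defines a class $\xi_0$ on the complement of $\pm\hat\gamma_0$. It counts the crossings of a transversal closed curve with $\gamma_0$.

Both classes restrict to $H^1(\VV;\R)\cong\R$. Take $0<\tau<\tau_*$ and push $\hat\gamma_\tau$ slightly into $\VV$. On the resulting cycle, $\xi_0=2k$ and $\xi=i(\gamma_\tau)\le\varepsilon$. Therefore
\[
i(g)=\xi(\hat g)=\frac{i(\gamma_\tau)}{2k}\,\xi_0(\hat g)\le2\varepsilon<\varepsilon_0 .
\]
By Proposition \ref{aux}(1), $g$ is a closed $f$-geodesic. This contradicts the assumption made at the beginning of Section \ref{sec4}, and the theorem is proved.
\end{proof}

\section{Systems without periodic orbits}\label{sec6}

\begin{theo}\label{sharp}
Let $Q$ be the two-torus or a sphere $S^n$ with $n\ge3$. There are a riemannian metric and a skew-symmetric algebroid structure on $TQ$, with the identity as anchor, such that Equations (\ref{ham}) for $H=\frac12|p|^2$ have no nonconstant periodic solution. On $Q=S^2$ there is such a system whose nonconstant periodic solutions all trace the same closed curve.
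\end{theo}

\begin{proof}
Let $Y$ be a vector field on $Q$ with finitely many zeros, equal to $\sum x^i\partial/\partial x^i$ in suitable coordinates near each of them. Choose a metric $\GG$ which is euclidean in these coordinates near the zeros and satisfies $Y(|Y|)\ge0$. This can be done by a conformal change: let $|Y|$ increase radially to a constant inside the coordinate balls, and keep it constant outside.

Away from the zeros put $U=Y/|Y|$, and let $\perp$ denote the component orthogonal to $U$. Define
\[
Dw=\frac{w^\perp-\GG(w,U)\,(\mathrm{grad}|Y|)^\perp}{|Y|}-\nabla^\GG_wU,
\]
\[
\nabla_wZ=\nabla^\GG_wZ+\GG(U,Z)\,Dw-\GG(Dw,Z)\,U .
\]
The tensor $D$ vanishes near the zeros. So $\nabla$ is a smooth metric connection on $Q$. Away from the zeros,
\[
\GG(\nabla_wY,w)=\GG(w,U)^2\,U(|Y|)+|w^\perp|^2\ge0,
\]
and at the zeros $\GG(\nabla_wY,w)=|w|^2$.

Thus $\GG(Y,\dot q)$ is nondecreasing along every geodesic of $\nabla$. Along a nonconstant periodic geodesic it must be constant. Such a geodesic then avoids the zeros and satisfies $\dot q^\perp=0$, so it traces a closed orbit of $Y$. By Subsection \ref{ex3}, the geodesics of $\nabla$ are the solutions of a system of the form (\ref{ham}).

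It remains to choose $Y$. On the torus we take a linear field with irrational slope. On $S^n$ with $n$ odd we take a field without zeros or closed orbits. Such a field exists by Wilson \cite{Wi} for $n\ge5$, and by Kuperberg \cite{Ku} for $n=3$.

On $S^n$ with $n$ even, start with a field along the meridians which flows from both poles towards the equator. Add a field tangent to the parallels and supported near the equator, whose restriction to the equator is a given field $W$ without zeros. The closed orbits of the sum are those of $W$. For $n\ge4$ we may choose $W$ without closed orbits. For $n=2$ the only closed orbit is the equator, and Theorem \ref{mech} shows that it is indeed a trajectory.
\end{proof}

All these systems admit the exact symplectic formulation of \cite{BLMM}. So that formulation does not imply the existence of periodic orbits, even on compact and fibrewise convex energy levels.

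\section{Examples revisited}\label{sec7}

\subsection{Chaplygin systems}
(See Subsection \ref{ex1}.) Theorem \ref{mech} applies whether or not the system is hamiltonizable.

\begin{coro}
A Chaplygin system of mechanical type with shape space $S^2$ or $\R P^2$ has a motion which is periodic modulo the symmetry group at every energy above the maximum of the potential.
\end{coro}

\subsection{A rolling body}
(See Subsection \ref{ex2}.) Take any such body, with any mass distribution, and any energy above the maximum of the gravitational potential. There is a rolling motion with this energy in which the point of contact runs periodically along a closed curve on the body. After each period, the body has undergone a fixed rigid motion of the plane. No symmetry of the body is required.

\subsection{Affine connections}
(See Subsection \ref{ex3}.) Here a closed geodesic means a closed immersed curve which is a geodesic up to parametrization.

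\begin{coro}
Every affine connection on $S^2$ has a closed geodesic. If there is $L$ such that every geodesic arc of length $L$, in an auxiliary metric, contains a pair of conjugate points, then there is a simple closed geodesic.
\end{coro}

\begin{proof}
The first assertion is Theorem \ref{main}. For the second one, suppose that there is an injective ray. It contains pairs of disjoint arcs of length $L+2$ which are arbitrarily close in the $C^1$ sense. Their normalized differences subconverge to a nonzero solution of the linearized equation along a geodesic arc, with no interior zeros. By Sturm's separation theorem, the interior of this arc contains no pair of conjugate points. So there is no injective ray, and Theorem \ref{loops} applies.
\end{proof}

\section{Conclusions and future work}

On the two-sphere, the existence of a periodic orbit does not depend on the Jacobi identity or on a variational principle. It is a consequence of reversibility and of the topology of plane curves. On spheres of higher dimension, a kinetic system on a skew-symmetric algebroid may have no periodic orbit at all.

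One question is left open. When there is an injective geodesic ray, we have not proved that the closed geodesic can be chosen simple. We do not know whether a reversible function on $S^2$ can have closed geodesics but no simple one.

It would also be interesting to treat nonholonomic systems with three degrees of freedom over $S^2$, such as a convex body which is allowed to spin, and to decide whether they have periodic orbits other than steady rotations.

\appendix

\section*{Appendix A: results used on parabolic equations and planar flows}

Equation (\ref{flow}) is uniformly parabolic. Since $\tf$ is smooth and odd, it satisfies the growth conditions and the symmetry condition of \cite{An1,An2,Oa}. We use the following results.

\smallskip
\noindent(A1) (Angenent \cite{An1}.) A smooth immersed closed curve determines a unique maximal solution, which depends continuously on it. Suppose that the initial length is bounded above and below, and that $\int\kappa^2ds$ is bounded. Then the solution exists for a uniform positive time. On compact subintervals of positive times within it, the curvature and all its derivatives are uniformly bounded.

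\smallskip
\noindent(A2) (Angenent \cite{An0,An2}.) Consider two closed solutions with different initial images. At each positive time they have finitely many intersections. This number is nonincreasing, tangencies occur only at isolated times, and the number drops strictly across each such time. The same holds:
\begin{itemize}
\item for an arc of a solution and a geodesic arc not contained in it, as long as the end points of each avoid the other;
\item for the self-intersections of a solution which is not a multiple cover;
\item for the zeros of $v$, with multiple zeros in place of tangencies, unless $v\equiv0$.
\end{itemize}
In particular, embedded curves remain embedded, disjoint curves remain disjoint, and solutions are unique backwards in time.

\smallskip
\noindent(A3) (Oaks \cite{Oa}.) An embedded closed solution with finite maximal existence time shrinks to a point.

\smallskip
\noindent(A4) (Poincar\'e--Bendixson.) Let a continuous flow be given on a compact subset of $S^2$. Suppose that its orbits are $C^1$ curves whose velocity is a continuous, nowhere vanishing function on the set. Then every minimal set is a periodic orbit.

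The classical proof of (A4) applies without change. All the orbits cross a short transversal in the same direction. By the Jordan curve theorem, the successive crossings of one orbit are monotone. So a recurrent orbit is periodic.

\section*{Appendix B: two elementary constructions}
\renewcommand{\thesection}{B}
\setcounter{definition}{0}

\begin{proof}[Proof of Proposition \ref{sweep}]
Let $B$ be a metric disc of small radius centred at a point of $|\Lambda|$. The circle $\partial B$ and all the smaller concentric circles meet each plaque of a box around $B$ at most twice. Since $\mu$ has no atoms, they satisfy $i<\varepsilon$ if the radius is small. The radii for which the circle is tangent to a plaque form a nowhere dense set, so we may assume that $\partial B$ is transversal to the leaves. It remains to contract $\partial B$ across the complementary disc $D$ without increasing $i$.

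By minimality, $|\Lambda|\cap D$ is a union of disjoint arcs of bounded length with end points on $\partial B$. These arcs depend continuously on their end points, which range over a Cantor set. So they can be grouped into finitely many families of nearby parallel arcs, lying in pairwise disjoint thin rectangles. The short sides of each rectangle lie on $\partial B$, and its long sides miss $|\Lambda|$. Each rectangle is foliated by short smooth \emph{ties} transversal to the arcs.

One of the rectangles cuts off a subdisc of $D$ containing no other rectangle. We first push the curve across this subdisc, which misses $|\Lambda|$. Next we slide one short side of the rectangle along the ties until it is very close to the other one. These moves do not change $i$.

What remains of the rectangle is a very narrow finger. We give it a sharply convex tip, so that it meets each plaque at most twice, and retract it across the plaques. This does not increase $i$, and it removes one rectangle. After finitely many steps the remaining disc misses $|\Lambda|$, and we contract it to a small disc. Corners are rounded off outside $|\Lambda|$, so that all the curves are smooth.
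\end{proof}

\begin{lemma}\label{closing}
Let $\Gamma$ be a closed geodesic of a reversible function on an oriented surface, and let $\alpha$ be a short arc of $\Gamma$. The function can be changed in an arbitrarily small neighbourhood of $\pm\hat\alpha$, remaining reversible, so that $\Gamma$ is still a geodesic and a neighbourhood of $\hat\Gamma$ is foliated by closed orbits.
\end{lemma}

\begin{proof}
Choose coordinates in which $\alpha=\{0\le x\le1,\ y=0\}$. Parametrize the solutions close to $y=0$, for $x$ near $0$, as $y=Y_0(x;a,b)$, where $(a,b)$ are the initial data. Following each of them backwards once around $\Gamma$, we obtain a solution $y=Y_1(x;a,b)$ for $x$ near $1$. Write
\[
Y_j=aA_j(x)+bB_j(x)+R_j(x;a,b),\qquad R_j=O(a^2+b^2).
\]

The Wronskians $A_jB_j'-B_jA_j'$ have the same sign, since the flow preserves orientation. So the two germs of plane curves $(A_j,B_j)$ turn around the origin in the same direction. Adding a full turn if necessary, we can join them by a curve $(A,B)$, defined on $[0,1]$, whose Wronskian never vanishes. With cut-off functions $\chi_0$ and $\chi_1$ at the two ends, put
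\[
Y=aA+bB+\chi_0R_0+\chi_1R_1 .
\]

The map $(x,a,b)\mapsto(x,Y,Y_x)$ is a diffeomorphism near $a=b=0$. Hence the graphs of $Y(\cdot\,;a,b)$ are the solutions of a smooth second order equation near $\hat\alpha$. This equation agrees with the given one near $x=0$ and $x=1$. We interpolate between the two equations by a cut-off in $(y,y')$, and extend the change to the opposite vectors as an odd function. Each graph then closes up with the geodesic arc that was used to define $Y_1$.
\end{proof}

\end{document}
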